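\documentclass[reqno]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\GF}{\mathrm{GF}}
\newcommand{\PG}{\mathrm{PG}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\col}{\operatorname{col}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\spn}[1]{\langle #1\rangle}

\begin{document}

\title{Integral characteristic roots, density and additive bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 05B35; Secondary 05C21, 11B75, 52C35}

\keywords{Characteristic polynomials, critical problem, nowhere-zero flows,
hyperplane covers, additive basis conjecture}

\begin{abstract}
We show that if $q$ is a root of the characteristic polynomial of a loopless
$\GF(q)$-representable matroid, then some restriction of rank $r$ has more than
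$qr/(500\ln q)$ elements. Up to the constant this is best possible, and it
determines the largest critical exponent at a given density to within an additive
constant. By a related argument we prove the additive basis conjecture of Jaeger,
Linial, Payan and Tarsi: given more than $50p^2\ln(5p)$ bases of $\GF(p)^n$, every
vector is the sum of a subfamily of their union. This extends the weak $3$-flow
theorem from graphs to all ternary matroids.
\end{abstract}

\maketitle

\section{Introduction}

A positive integer root of a chromatic or flow polynomial records that a certain
coloring or flow does not exist, and one would like to know what structure is
responsible. Kung and Royle \cite{KR} answered this for flow polynomials
\emph{all} of whose roots are integers: the graph is the dual of a planar chordal
graph. Zhang and Dong \cite{ZD} have recently shown that it is enough for all the
roots to be real. In this paper we ask what a \emph{single} integral root forces,
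for the characteristic polynomial $\chi(M;\lambda)$ of an arbitrary matroid $M$
representable over a finite field.

For chromatic polynomials the greedy algorithm gives an answer, since a graph with
no $q$-coloring has a subgraph of minimum degree at least $q$. Oxley \cite{Ox}
extended this argument to matroids with small cocircuits. However, a sparse matroid
need not have small cocircuits, as the cocycle matroids of cubic graphs of large
girth show. We prove that nearly the same conclusion holds regardless. The
\emph{density} $d(M)$ of a loopless matroid is the maximum of $|X|/\rank X$ over
non-empty sets $X$ of elements.

\begin{theorem}\label{density}
Let $M$ be a loopless matroid representable over $\GF(q)$. If $\chi(M;q)=0$, then
\[
d(M)>\frac{q}{500\ln q}.
\]
\end{theorem}

The logarithm cannot be removed. If $q=2^k$, then $q$ is a characteristic root of
the binary projective geometry $\PG(k,2)$, whose density is less than
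$2q/\log_2q$. The earlier bounds known to us are exponentially weaker. The covering
argument in Jaeger's proof of the $8$-flow theorem \cite{Ja} gives $d(M)>k$ when
$q=s^k$ and $M$ is representable over $\GF(s)$ (see Kung \cite{Ku}). For prime $q$,
Nagy, Pach and Tomon \cite{NPT} obtained a bound of order $\log q/\log\log q$,
building on the proof by Nagy and Pach \cite{NP} of the Alon--Jaeger--Tarsi
conjecture for large primes.

Theorem~\ref{density} is empty for small $q$. When $q=3$, the question is whether
the root keeps the density bounded away from $1$. For flow polynomials this is the
weak $3$-flow conjecture, proved by Thomassen \cite{Th}. As an approach to that
conjecture, Jaeger, Linial, Payan and Tarsi \cite{JLPT} proposed the
\emph{additive basis conjecture}. It asserts that for each prime $p$ there is a
number $k$, independent of $n$, such that the subset sums of any $k$ bases of
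$\GF(p)^n$ exhaust the space. Alon, Linial and Meshulam \cite{ALM} showed that
about $p\log n$ bases suffice. Nagy, Pach and Tomon \cite{NPT} proved a weakening
for $p\ge5$, in which more coefficients than $0$ and $1$ are allowed. Our second
theorem is the conjecture itself.

\begin{theorem}\label{additive}
Let $p$ be a prime and let $k>50p^2\ln(5p)$. Given any $k$ bases of $\GF(p)^n$,
every vector of $\GF(p)^n$ is the sum of a subfamily of their union, taken with
repetitions.
\end{theorem}

It follows that a loopless ternary matroid with $\chi(M;3)=0$ has density greater
than $1+1/1218$.

Both proofs begin by passing to a minor that minimizes a weighted count of
independent or spanning sets, with a penalty for what has been removed. In that
minor, each possible obstruction can be planted in a random set at a controlled
cost, and so there are few obstructions. Counting by planting is a familiar idea;
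Easo, Severo and Tassion \cite{EST} use it for the cutsets of a graph. We finish the
first proof with Whitney's broken circuits \cite{Wh} and an induction on ratios, of
the kind used by Sokal \cite{So} for chromatic roots. We finish the second with the
local lemma.

Sections~\ref{prelim}--\ref{covers} prove Theorem~\ref{density}.
Section~\ref{bases}, which can be read on its own, proves Theorem~\ref{additive}.
In Section~\ref{critical} we give consequences for critical exponents, deduce the
abelian case of Pyber's conjecture on coset covers, and mention some open questions.

\section{Preliminaries}\label{prelim}

Our argument needs affine hyperplanes as well as linear ones. Let $V$ be a
finite-dimensional vector space over $\GF(q)$. An \emph{arrangement} is a finite
family
\[
H_e=\{x\in V: v_e(x)=b_e\},\qquad e\in E,
\]
where the $v_e$ are non-zero linear forms. Repeated hyperplanes are allowed. For
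$S\subseteq E$, let $\spn S$ be the span of the $v_e$ with $e\in S$, let $\rank S$
be its dimension, and let $H_S=\bigcap_{e\in S}H_e$. If $W$ is a subspace of $V^*$,
then $S$ is \emph{independent modulo $W$} when its forms have linearly independent
images in $V^*/W$. We write $S+f$ for $S\cup\{f\}$.

Affine subspaces are always non-empty. For an affine subspace $L$, let $N(L)$ be
the space of linear forms constant on $L$; its dimension is the codimension of $L$.
If $S$ is independent modulo $N(L)$, then $L\cap H_S$ is non-empty and
$N(L\cap H_S)=N(L)+\spn S$. We use the following fact repeatedly:
\begin{equation}\label{meet}
\text{if $L$ meets $H_g$ and $v_g\in N(L)$, then $L\subseteq H_g$.}
\end{equation}

For $B\subseteq E$, let $Z_L(B)$ be the proportion of the points of $L$ lying on no
$H_g$ with $g\in B$, and put $Z(B)=Z_V(B)$. If the $v_e$ represent a rank-$r$
matroid $M$ and every $b_e$ is zero, then by inclusion and exclusion (Crapo and Rota
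\cite{CR}),
\begin{equation}\label{crapo}
\chi(M;q)=q^rZ(E).
\end{equation}

Fix a linear order on $E$ and a subset $B\subseteq E$. Suppose that $L$ is
contained in no $H_g$ with $g\in B$. Let $\Delta(L)$ consist of the sets
$S\subseteq B$, independent modulo $N(L)$, for which there is no non-empty
$T\subseteq S$ and $g\in B$ with
\[
g<\min T\qquad\text{and}\qquad L\cap H_T\subseteq H_g.
\]
This is the broken-circuit complex of the arrangement that $B$ induces on $L$. It
is closed under taking subsets and is contained in $\Delta=\Delta(V)$.

The \emph{pattern} of a point $x\in V$ is the set $\{g\in B:x\in H_g\}$. For a
pattern $X$, let $a(X)$ be the proportion of the points of $V$ having that pattern,
and let
\[
u_L(X)=\sum_{S\in\Delta(L),\ S\subseteq X}(-1)^{|S|}.
\]
The next lemma expresses a count on $L$ as an average over the whole space.

\begin{lemma}\label{identity}
If $L$ is contained in no $H_g$ with $g\in B$, then
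$Z_L(B)=\sum_Xa(X)u_L(X)$, where the sum is over all patterns.
\end{lemma}

\begin{proof}
Suppose that $x\in L$ has a non-empty pattern $X$, and let $f=\min X$. Let
$S\in\Delta(L)$ be a subset of $X-f$. If $v_f\in N(L)+\spn S$, then
$L\cap H_S\subseteq H_f$ by \eqref{meet}, which is impossible. Thus $S+f$ is
independent modulo $N(L)$. Also, if $T\subseteq X$ and $L\cap H_T\subseteq H_g$
with $g\in B$, then $g\in X$ and so $g\ge f$. Hence $S+f\in\Delta(L)$, and the
terms of $u_L(X)$ cancel in pairs.

As $u_L(\emptyset)=1$, averaging over $x\in L$ gives
$Z_L(B)=\sum_{S\in\Delta(L)}(-1/q)^{|S|}$. Every $S\in\Delta(L)$ is independent, so
averaging over $x\in V$ gives the same sum.
\end{proof}

The \emph{components} of a pattern $X$ are the connected components of the matroid
represented by its forms. The space $\spn X$ is the direct sum of their spans.

\begin{lemma}\label{extend}
If $Y$ is a union of components of a pattern, then every $S\in\Delta$ contained in
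$Y$ extends to a basis of $Y$ belonging to $\Delta$.
\end{lemma}

\begin{proof}
If $S$ is not a basis, let $f$ be the least element of $Y$ with
$v_f\notin\spn S$. It suffices to show that $S+f\in\Delta$. Otherwise there are
$T\subseteq S+f$ containing $f$ and $g\in B$ with $g<\min T$ and
$H_T\subseteq H_g$. Then $g$ is in the pattern and $v_g\in\spn T$, so $g\in Y$.
Since $g<f$, we have $v_g\in\spn S\cap\spn T=\spn{T-f}$. Thus $T-f$ is non-empty
and $H_{T-f}\subseteq H_g$, contrary to $S\in\Delta$.
\end{proof}

\section{Balanced arrangements}\label{balanced}

In the lemmas of Sections~\ref{balanced}--\ref{covers} we assume that $q\ge60$, and
we put
\[
\theta=\frac{60}{q},\qquad \psi(k)=\sum_{i=1}^k\frac{e^{-\theta i}}{i}.
\]
Then $\psi(\infty)=-\ln(1-e^{-\theta})\le\ln(1+1/\theta)<\ln q-2$.

Let $U$ be a subspace of $V^*$. The elements $f\in E$ with $v_f\notin U$ fall into
\emph{classes modulo $U$}, with $f$ and $g$ in the same class when
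$U+\spn f=U+\spn g$. Put $\varphi_f(U)=\psi(k)$ if $f$ lies in a class of size $k$,
and $\varphi_f(U)=\psi(\infty)+1$ if $v_f\in U$. Each $\varphi_f$ is non-decreasing
as $U$ grows. Let $\varphi=\sum_{f\in E}\varphi_f$, and for a subspace $W$ define
\[
R(W)=\sum_S\theta^{|S|}\exp\bigl(-\theta\varphi(W+\spn S)\bigr),
\]
where $S$ ranges over the subsets of $E$ that are independent modulo $W$. We call
the arrangement \emph{balanced} if
\[
R(W)\ge e^{-(\dim W)/8}R(0)\qquad\text{for every subspace $W$ of $V^*$.}
\]
This condition does not involve the constants $b_e$.

\begin{lemma}\label{reduce}
Suppose that $E$ has $m\ge1$ elements and rank $r$, where $m\le qr/(500\ln q)$.
Then there is a subspace $W_0$ such that $E'=\{e:v_e\notin W_0\}$ is non-empty and
induces a balanced arrangement on every affine subspace $L_0$ with $N(L_0)=W_0$.
\end{lemma}

\begin{proof}
Choose $W_0$ to minimize $R(W)e^{(\dim W)/8}$. We have $R(0)\le e^{\theta m}$, and
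the term $S=\emptyset$ shows that $R(W_0)\ge e^{-\theta m(\psi(\infty)+1)}$. Hence
\[
\dim W_0\le8\theta m\ln q<r,
\]
and so $E'$ is non-empty. After choosing an origin in $L_0$, we may identify its
dual space with $V^*/W_0$. For $W\supseteq W_0$, the value at $W/W_0$ of the
function $R$ of the induced arrangement is $R(W)$, up to a constant factor coming
from $E-E'$. The choice of $W_0$ now gives the result.
\end{proof}

Dividing the terms of $R(W)$ by their sum gives a probability distribution $P_W$ on
the sets independent modulo $W$. We write $\Ex_W$ for its expectation, and put
\[
\Gamma_W(S)=\varphi(W+\spn S)-\varphi(\spn S).
\]
Every element of $E$ makes a non-negative contribution to $\Gamma_W(S)$.

\begin{lemma}\label{gain}
Suppose that the arrangement is balanced and $\dim W=n$. Then
$\Ex_W\Gamma_W\le n/(8\theta)$. Moreover, at most $n/(8\theta)$ elements $e$ have
$v_e\in W$.
\end{lemma}

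\begin{proof}
Keeping only those terms of $R(0)$ that are independent modulo $W$, we get
$R(0)\ge R(W)\,\Ex_We^{\theta\Gamma_W}$. The first statement follows from Jensen's
inequality. If $v_e\in W$ and $S$ is independent modulo $W$, then
$v_e\notin\spn S$, so $e$ contributes at least $1$ to $\Gamma_W(S)$. This gives the
second statement.
\end{proof}

\section{Ties and links}\label{links}

Throughout this section the arrangement is balanced, and $\Delta$ is defined by an
arbitrary fixed set $B\subseteq E$.

Let $L$ be any affine subspace. A \emph{tie over $L$} is a non-empty set
$J\in\Delta$, independent modulo $N(L)$, for which some $g\in B$ satisfies
\begin{equation}\label{tie}
L\cap H_J\subseteq H_g,\qquad v_g=w+\sum_{f\in J}c_fv_f,
\end{equation}
with $w\in N(L)$ and every $c_f\ne0$. If this holds with $w\ne0$, we call $J$ a
\emph{link over $L$} and $g$ a \emph{witness} for it.

Let $\pi(S)$ be the number of subsets of $S$ that belong to $\Delta$, and let
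$\pi_L(S)$ be the number of these that contain no link over $L$.

\begin{lemma}\label{nolink}
If $L$ has codimension $n$ and $W=N(L)$, then
\[
\Ex_W\,\frac{\pi_L(S)}{\pi(S)}\ge e^{-n/2}.
\]
\end{lemma}

\begin{proof}
Call $f$ a \emph{leader} of $T$ if it is the least element of some link over $L$
contained in $T$, and let $h(T)$ be the number of leaders of $T$.

Fix a set $S'$ independent modulo $W$ and a subset $T'\in\Delta$ of $S'$. Let $F$
be the set of all $f\notin S'$ such that $S'+f$ is independent modulo $W$, the set
$T'+f$ is in $\Delta$, and $f$ is a leader of $T'+f$. We claim that
\begin{equation}\label{insert}
\sum_{f\in F}P_W(S'+f)\le4\theta\,\Gamma_W(S')\,P_W(S').
\end{equation}

Let $K$ be a class modulo $W+\spn{S'}$. It is a union of classes modulo
$\spn{S'}$; let $K_1$ be a largest one. For each $f\in F\cap K_1$, choose a link
$J\subseteq T'+f$ with least element $f$, and a witness $g$. Since $c_f\ne0$ in
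\eqref{tie}, we have $g\in K$. Since $w\ne0$ and $W\cap\spn{S'+f}=0$, we have
$g\notin K_1$.

Suppose that two elements $f<f'$ of $F\cap K_1$, with links $J$ and $J'$, have the
same witness $g$. Then $L\cap H_{S'+f}$ and $L\cap H_{S'+f'}$ both equal
$L\cap H_{S'}\cap H_g$, so the hyperplanes indexed by $J\cup J'$ have a common
point. The space $\spn{S'+f}=\spn{S'+f'}$ meets $W$ only in $0$, so the two
expressions \eqref{tie} for $v_g$ have the same $w$. Therefore $v_f$ lies in the
span of $J''=(J-f)\cup J'$, and $H_{J''}\subseteq H_f$ by \eqref{meet}. But
$J''\subseteq T'+f'$ and $f<\min J''$, which contradicts $T'+f'\in\Delta$.

The witnesses are therefore distinct, and $|F\cap K|\le2|K-K_1|$. Adding an element
$f\in K$ to $S'$ increases $\varphi(W+\spn{S'})$ by at least $|K|$, so
\[
P_W(S'+f)\le\theta e^{-\theta|K|}P_W(S').
\]
On the other hand, each element of $K-K_1$ lies in a class modulo $\spn{S'}$ of
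some size $k\le|K|/2$. Its contribution to $\Gamma_W(S')$ is
$\psi(|K|)-\psi(k)\ge\frac12e^{-\theta|K|}$. Summing over $K$ proves
\eqref{insert}.

Now consider the polynomial
\[
\pi(S,z)=\sum_{T\in\Delta,\ T\subseteq S}z^{h(T)},\qquad 0\le z\le1,
\]
which runs from $\pi_L(S)\ge1$ at $z=0$ to $\pi(S)$ at $z=1$. If $f$ is a leader of
$T$, then $h(T)-1\ge h(T-f)$. Also $\pi(S,z)\ge\pi(S-f,z)$. Hence
\[
\frac{d}{dz}\ln\pi(S,z)\le
\sum_{T\in\Delta,\ T\subseteq S}\ \ \sum_{f\text{ a leader of }T}
\frac{z^{h(T-f)}}{\pi(S-f,z)}.
\]
Multiply by $P_W(S)$, sum over $S$, and group the terms according to $S'=S-f$ and
$T'=T-f$. For fixed $S'$, the numbers $z^{h(T')}/\pi(S',z)$ add up to $1$. So
\eqref{insert} and Lemma~\ref{gain} give
\[
\frac{d}{dz}\,\Ex_W\ln\pi(S,z)\le4\theta\,\Ex_W\Gamma_W\le\frac n2.
\]
Integrating from $0$ to $1$ and applying Jensen's inequality completes the proof.
\end{proof}

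Let $W$ be a subspace containing $N(L)$, and let $I\in\Delta$ be independent modulo
$N(L)$. The \emph{core} of a set consists of those of its elements that have a
non-zero coefficient in some linear dependency of the set modulo $W$. We say that
$I$ is \emph{anchored to $(W,L)$} if it can be built by starting with its core and
repeatedly taking the union with a tie $J\subseteq I$ over $L$, where each $J$
either is a link over $L$ or meets the set built so far. The empty set is anchored.

\begin{lemma}\label{anchored}
If $\dim W=n$, then $\sum_I(\theta/4)^{|I|}\le2^n$, where the sum is over all sets
anchored to $(W,L)$.
\end{lemma}

\begin{proof}
For each anchored set $I$, put $W_I=W+\spn I$ and choose an affine subspace
$L_I\subseteq L\cap H_I$ with $N(L_I)=W_I$. Consider all triples $(I,S',T')$ in
which $I$ is anchored, $S'$ is independent modulo $W_I$, and $T'\in\Delta$ is a
subset of $S'$ containing no link over $L_I$. Put $S=I\cup S'$ and $T=I\cup T'$.
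Note that $S$ is independent.

Let $J\subseteq T$ be a tie over $L$ that is a link over $L$ or meets $I$. We claim
that $J\subseteq I$. Indeed, in \eqref{tie} the vector
$w+\sum_{f\in J\cap I}c_fv_f$ is a non-zero element of $W_I$. So if $J-I$ were
non-empty, it would be a link over $L_I$ contained in $T'$.

This has two consequences. First, $T\in\Delta$. For suppose that $J\subseteq T$ and
$g\in B$ satisfy $g<\min J$ and $H_J\subseteq H_g$. By \eqref{meet} we may shrink
$J$ to the support of $v_g$, and then $J$ is a tie over $L$. By the claim, $J$ is
contained in $I$ or in $T'$. This is impossible, as both are in $\Delta$.

Second, $T$ determines $I$. The core of $T$ equals the core of $I$, because $T'$ is
independent modulo $W_I$. If another triple, with anchored set $I'$, gives the same
$T$, then $I$ and $I'$ have the same core. Applying the claim in turn to the ties
used to build $I'$ gives $I'\subseteq I$, and by symmetry $I'=I$.

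Thus distinct triples give distinct pairs $(S,T)$ with $S$ independent,
$T\subseteq S$ and $T\in\Delta$. The weights $P_0(S)/\pi(S)$ of all such pairs add
up to $1$. We have $\pi(S)\le2^{|I|}\pi(S')$. Since $\varphi$ is monotone and the
arrangement is balanced,
\[
P_0(S)\ge\theta^{|I|}\,\frac{R(W_I)}{R(0)}\,P_{W_I}(S')
\ge\theta^{|I|}e^{-(n+|I|)/8}P_{W_I}(S').
\]
Summing over all triples and using Lemma~\ref{nolink}, we obtain
\[
1\ge\sum_I(\theta/2)^{|I|}e^{-(n+|I|)/8}\;
\Ex_{W_I}\frac{\pi_{L_I}(S')}{\pi(S')}
\ge\sum_I(\theta/2)^{|I|}e^{-5(n+|I|)/8}.
\]
As $e^{5/8}<2$, the lemma follows.
\end{proof}

\section{Covers by hyperplanes}\label{covers}

We now show that the only patterns contributing to Lemma~\ref{identity} are spanned
by anchored sets.

\begin{lemma}\label{patterns}
Suppose that the arrangement is balanced. If $L$ has codimension $n$ and is
contained in no $H_g$ with $g\in B$, then
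\[
\sum_X|u_L(X)|\,(\theta/12)^{\rank X}\le4^n.
\]
\end{lemma}

\begin{proof}
Put $W=N(L)$ and let $X$ be a pattern. Let $X_0$ be the union of those components
$Y$ of $X$ for which $W\cap\spn X$ has a non-zero projection on $\spn Y$, and let
$X_1=X-X_0$. Then
\begin{equation}\label{skew}
\spn{X_1}\cap(W+\spn{X_0})=0.
\end{equation}
Write each set $S$ in the sum $u_L(X)$ as $S_0\cup S_1$, with $S_i\subseteq X_i$.
Fix $S_0$ and put $L_1=L\cap H_{S_0}$. By \eqref{skew}, $L_1\cap H_{X_1}$ is
non-empty. Call a component $Y$ of $X_1$ \emph{attached} if some $g\in B$ satisfies
\[
L_1\cap H_{X_1}\subseteq H_g,\qquad v_g=w+y,
\]
where $0\ne w\in N(L_1)$ and $y\in\spn{X_1}$ has a non-zero projection on $\spn Y$.

Suppose that a component $Y$ of $X_1$ is not attached, and let $f=\min Y$. We show
that if $S=S_0\cup S_1$ is in $\Delta(L)$ and $f\notin S$, then $S+f\in\Delta(L)$.
The terms of $u_L(X)$ with the given $S_0$ then cancel in pairs.

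If $v_f\in W+\spn S$, then $v_f\in\spn{S\cap Y}$ by \eqref{skew}, and so
$H_{S\cap Y}\subseteq H_f$. This contradicts $S\in\Delta$, so $S+f$ is independent
modulo $W$. Next, suppose that $T\subseteq S+f$ and $g\in B$ satisfy $g<\min T$ and
$L\cap H_T\subseteq H_g$. As $S\in\Delta(L)$, the element $f$ belongs to $T$ and has
a non-zero coefficient when $v_g$ is expanded in $T$ modulo $W$. Thus $v_g=w+y$,
where $w\in N(L_1)$ and $y\in\spn{X_1}$ has a non-zero projection on $\spn Y$. Also
$L_1\cap H_{X_1}\subseteq H_g$. Since $Y$ is not attached, $w=0$. But now
$H_{X_1}\subseteq H_g$ by \eqref{meet}, so $g\in X$, and the projection shows that
$g\in Y$. This contradicts $g<f$.

Consequently, $|u_L(X)|$ is at most the number of pairs $(S_0,S_1)$ for which every
component of $X_1$ is attached. For each such pair, use Lemma~\ref{extend} to
extend $S_i$ to a basis $I_i\in\Delta$ of $X_i$.

The set $I_0$ is anchored to $(W,V)$. To see this, note that its core meets every
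component of $X_0$. The support in $I_0$ of any element of $X_0$ is a tie. Since a
component is a connected matroid, these supports lead from any one of its basis
elements to all the others.

The set $I_1$ is anchored to $(N(L_1),L_1)$. It is independent modulo $N(L_1)$ by
\eqref{skew}. For each component $Y$ of $X_1$, the support in $I_1$ of the vector
$y$ above meets $Y$, and it is a link over $L_1$ by \eqref{meet}. The rest of
$I_1\cap Y$ is then reached by ties as before.

Finally, $I_0$ and $I_1$ determine $X$, which is the set of $g\in B$ with
$H_{I_0\cup I_1}\subseteq H_g$. Two applications of Lemma~\ref{anchored} bound the
sum in the statement by
\begin{align*}
\sum_{I_0}(\theta/12)^{|I_0|}\sum_{S_0}\sum_{I_1}2^{|I_1|}(\theta/12)^{|I_1|}
&\le\sum_{I_0}(\theta/12)^{|I_0|}\sum_{S_0\subseteq I_0}2^{n+|S_0|}\\
&=2^n\sum_{I_0}(\theta/4)^{|I_0|}\le4^n.\qedhere
\end{align*}
\end{proof}

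\begin{lemma}\label{ratio}
In a balanced arrangement, $Z(B)\ge(1-4/q)Z(B-e)$ whenever $e\in B\subseteq E$.
\end{lemma}

\begin{proof}
We prove by induction on $|B|$ that
\begin{equation}\label{compare}
Z_L(B)\le4^nZ(B)\qquad\text{for every affine subspace $L$ of codimension $n$.}
\end{equation}
Since $Z(B)=Z(B-e)-Z_{H_e}(B-e)/q$, the inequality \eqref{compare} for $B-e$
implies the statement of the lemma for $B$ and $e$.

Assume that \eqref{compare} holds for all proper subsets of $B$. We may suppose that
$L$ is contained in no $H_g$ with $g\in B$, as otherwise $Z_L(B)=0$. Let $X$ be a
non-empty pattern of rank $t$. By induction,
\[
a(X)\le q^{-t}Z_{H_X}(B-X)\le(4/q)^tZ(B-X)\le(4/q)^t(1-4/q)^{-|X|}Z(B).
\]
Lemma~\ref{gain} gives $|X|\le tq/480$, so
$(1-4/q)^{-|X|}\le e^{8|X|/q}\le(5/4)^t$. Hence
\[
a(X)\le(5/q)^tZ(B)=(\theta/12)^tZ(B),
\]
and this also holds for $X=\emptyset$. Now \eqref{compare} follows from
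Lemmas~\ref{identity} and~\ref{patterns}.
\end{proof}

By \eqref{crapo}, Theorem~\ref{density} is contained in part (b) of the following
result. A cover is \emph{irredundant} if no proper subfamily is a cover.

\begin{theorem}\label{cover}
Consider an arrangement of $m\ge1$ affine hyperplanes over $\GF(q)$, of rank $r$.

{\rm(a)} If it is an irredundant cover of the space, then $m>qr/(500\ln q)$.

{\rm(b)} If the matroid of its linear forms has density at most $q/(500\ln q)$,
then the proportion of uncovered points is at least $(1-4/q)^m>0$.
\end{theorem}

\begin{proof}
Suppose that $m\le qr/(500\ln q)$. Since $m\ge r$, this forces $q\ge60$. Take $W_0$
and $E'$ from Lemma~\ref{reduce}, and choose $e\in E'$. The affine subspaces $L_0$
with $N(L_0)=W_0$ partition the space, and each of them satisfies
\[
Z_{L_0}(E)\ge(1-4/q)Z_{L_0}(E-e).
\]
Indeed, both sides vanish if $L_0$ lies in a hyperplane indexed by $E-E'$.
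Otherwise it misses all these hyperplanes, and Lemma~\ref{ratio} applies. Averaging
gives $Z(E)\ge(1-4/q)Z(E-e)$. This is impossible for an irredundant cover, which
proves (a). The hypothesis of (b) passes to $E-e$, so (b) follows by induction on
$m$.
\end{proof}

\section{Additive bases}\label{bases}

In this section $p$ is a prime, and
\[
\gamma=\frac1{5p},\qquad \Lambda=\frac1\gamma\ln\frac1\gamma,
\]
so that $2\Lambda/\gamma=50p^2\ln(5p)$. We work with families of vectors, in which
repeated vectors count as different elements.

Let $Y$ be such a family. The \emph{support} of a linear form $\xi$ on $\spn Y$ is
$T_\xi=\{e\in Y:\xi(e)\ne0\}$. A non-zero form is \emph{indecomposable} if it is not
the sum of two non-zero forms with disjoint supports.

\begin{lemma}\label{few}
Let $E$ be a family of more than $2\Lambda n/\gamma$ non-zero vectors in
$\GF(p)^n$. Then there is a non-empty subfamily $Y$ such that, for every $e\in Y$,
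\[
\sum_{\xi}\exp(-4\gamma|T_\xi|)\le\frac\gamma2,
\]
where the sum is over the indecomposable forms on $\spn Y$ with $\xi(e)\ne0$.
\end{lemma}

\begin{proof}
A \emph{coloop} of a family $S$ is an element $x\in S$ outside $\spn{S-x}$. Let
$\col(S)$ be the number of coloops. For $Y\subseteq E$, put
\[
Q(Y)=\sum_{S\subseteq Y,\ \spn S=\spn Y}
\gamma^{|S|}(1-\gamma)^{|Y-S|}\exp(-\Lambda\col(S)).
\]
Then $0<Q(Y)\le1$. Choose $Y$ to minimize $Q(Y)\exp(2\Lambda\rank Y-\gamma|Y|)$.
This quantity equals $1$ for the empty family and is less than $1$ for $E$, so $Y$
is non-empty. Let $\mu$ be the probability distribution obtained by normalizing the
terms of $Q(Y)$.

Let $S\subseteq Y$ span $\spn Y$. For each coloop $x$ of $S$, let $\xi_x$ be the
form that is $1$ on $x$ and $0$ on $S-x$. Define a graph $G(S)$ on the coloops of
$S$ by joining $x$ and $y$ when the supports of $\xi_x$ and $\xi_y$ meet.

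Fix $e\in Y$. Let $\xi$ be an indecomposable form whose support $T$ contains $e$,
and put $d=\rank Y-\rank(Y-T)$. Since $e\notin\spn{Y-T}$, we may choose a
$d$-element set $D\subseteq T$ that contains $e$ and is a basis of $\spn Y$ modulo
$\spn{Y-T}$. The choice of $Y$ gives
\begin{equation}\label{minimal}
Q(Y-T)\ge Q(Y)\exp(2\Lambda d-\gamma|T|).
\end{equation}
Let $\mu_T$ be the distribution obtained by normalizing the terms of $Q(Y-T)$. Draw
$S'$ from $\mu_T$ and put $S=S'\cup D$. Then $S$ spans $\spn Y$, and its coloops are
those of $S'$ together with the elements of $D$. By \eqref{minimal} and the
inequality $1-\gamma\ge\exp(-2\gamma)$,
\begin{equation}\label{plant}
\mu(S)\ge\gamma^d\exp(\Lambda d-3\gamma|T|)\,\mu_T(S').
\end{equation}

We have $\xi=\sum_{x\in D}\xi(x)\xi_x$, with all coefficients non-zero. As $\xi$ is
indecomposable, $D$ induces a connected subgraph of $G(S)$. Let $b$ be the number of
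vertices of $G(S)$ outside $D$ that have a neighbor in $D$. For $y\in D$, the
support of $\xi_y$ is contained in $T$. So if $x$ is one of these $b$ vertices, then
$\xi_x$ is non-zero on some element of $T$, and $x$ is not a coloop of $S'\cup T$.
Every coloop of $S'\cup T$ is a coloop of $S$, and therefore
\[
\col(S'\cup T)\le\col(S')+d-b.
\]
With \eqref{minimal}, this yields
$\mu(S'\cup T)\ge\gamma^{|T|}\exp(\Lambda b-\gamma|T|)\,\mu_T(S')$. The left side
sums over $S'$ to at most $1$. By Jensen's inequality, and since $\gamma\le1/10$,
\begin{equation}\label{boundary}
\Ex\,b\le\frac{\gamma+\ln(1/\gamma)}{\Lambda}\,|T|\le1.1\,\gamma|T|,
\qquad\text{and so}\qquad \Ex\,2^{-b}\ge\exp(-\gamma|T|).
\end{equation}

Now fix $S$ instead, with $e$ a coloop of $S$. Keep each vertex of $G(S)$
independently with probability $\frac12$. A given connected set $D$ containing $e$
is the component of $e$ with probability $2^{-d-b}$, and these events are disjoint.
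At most $p^d$ forms $\xi$ give rise to the same $S$ and $D$. Hence the numbers
$p^{-d}2^{-d-b}$, taken over all pairs $(\xi,S')$ that produce $S$, add up to at
most $1$. Multiply by $\mu(S)$ and sum over $S$. Using \eqref{plant} and
\eqref{boundary}, we get
\[
\sum_\xi\Bigl(\frac{\gamma\exp\Lambda}{2p}\Bigr)^{d}\exp(-4\gamma|T_\xi|)\le1.
\]
Here $d\ge1$, $1/(2p)\ge\gamma$ and $\exp\Lambda\ge\gamma^{-10}$. So the sum in the
statement is at most $\gamma^8\le\gamma/2$.
\end{proof}

The last step of the next proof is a character argument of the kind used in
\cite{ALM,NP,NPT}.

\begin{lemma}\label{subspace}
If $Y$ is as in Lemma~\ref{few}, then every vector of $\spn Y$ is the sum of a
subfamily of $Y$.
\end{lemma}

\begin{proof}
For each $e\in Y$, choose a non-zero $t_e\in\GF(p)$ uniformly and independently.
For an indecomposable form $\xi$, let $A_\xi$ be the event that $\xi(e)\ne t_e$ for
all $e\in T_\xi$, and put $z_\xi=\exp(-4\gamma|T_\xi|)$. This event is independent
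of the collection of all $A_\eta$ with $T_\eta\cap T_\xi=\emptyset$.
Lemma~\ref{few} shows that $z_\eta\le\frac12$, so $1-z_\eta\ge\exp(-2z_\eta)$, and
then that
\[
z_\xi\prod_{\eta:\,T_\eta\cap T_\xi\ne\emptyset}(1-z_\eta)
\ge\exp(-5\gamma|T_\xi|)
\ge\Bigl(1-\frac1{p-1}\Bigr)^{|T_\xi|}=\Pr(A_\xi).
\]
This is the hypothesis of the Lov\'asz local lemma \cite[Lemma 5.1.1]{AS}, so we may
fix the $t_e$ in such a way that no $A_\xi$ occurs. Every non-zero form is a sum of
indecomposable forms with disjoint supports. Hence every non-zero form $\xi$ has
$\xi(e)=t_e$ for some $e\in Y$.

Let $\omega$ be a primitive complex $p$th root of unity, and consider the element
\[
\prod_{e\in Y}\bigl([0]-\omega^{-t_e}[e]\bigr)
\]
of the complex group algebra of $\spn Y$. Its image under the character
$x\mapsto\omega^{\xi(x)}$ is $\prod_e(1-\omega^{\xi(e)-t_e})$, which is non-zero
precisely when $\xi=0$. The element is therefore a non-zero multiple of
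$\sum_{x\in\spn Y}[x]$. But when the product is expanded, only sums of subfamilies
of $Y$ appear.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{additive}]
Let $E$ be the union of the $k$ bases. Choose a subspace $U$, maximal with the
property that each of its vectors is the sum of a subfamily of $E\cap U$. The zero
subspace has this property. Suppose that $U$ has codimension $n'>0$. At least $kn'$
members of $E$ lie outside $U$. Apply Lemmas~\ref{few} and~\ref{subspace} to their
images in the quotient by $U$. We obtain a non-empty family $Y\subseteq E-U$ whose
subfamily sums meet every coset of $U$ in $U+\spn Y$. Then $U+\spn Y$ also has the
property, a contradiction. Hence $U$ is the whole space.
\end{proof}

\begin{corollary}\label{ternary}
If $M$ is a loopless ternary matroid and $d(M)\le1+1/1218$, then $\chi(M;3)>0$.
\end{corollary}

\begin{proof}
Put $k=1219$, which exceeds $450\ln15$. The hypothesis says that
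$k(|X|-\rank X)\le|X|$ for every set $X$. By Edmonds' packing theorem \cite{Ed},
this is the condition for the dual of $M$ to have $k$ disjoint bases. Represent the
dual by vectors $a_e$ over $\GF(3)$. By Theorem~\ref{additive}, there are
$\epsilon_e\in\{0,1\}$ with $\sum\epsilon_ea_e=-\sum a_e$. Then
$\sum(1+\epsilon_e)a_e=0$ is a dependency with no zero coefficient, and
$\chi(M;3)$ counts such dependencies.
\end{proof}

For the cocycle matroid of a graph, this recovers Thomassen's theorem \cite{Th} that
sufficiently edge-connected graphs have nowhere-zero $3$-flows, although with a much
larger constant.

\section{Critical exponents and coset covers}\label{critical}

The \emph{critical exponent} $c(M;s)$ of a loopless $\GF(s)$-representable matroid
is the least positive integer $c$ with $\chi(M;s^c)\ne0$. Determining it is the
critical problem of Crapo and Rota \cite{CR}. The covering argument mentioned in the
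introduction gives $c(M;s)\le\lceil d(M)\rceil$.

\begin{corollary}\label{exponent}
If $M$ is loopless and $\GF(s)$-representable, and $d(M)\le d$ where $d\ge2$, then
\[
c(M;s)\le\bigl\lceil\log_s(10^4\,d\ln d)\bigr\rceil.
\]
\end{corollary}

\begin{proof}
We have $\ln(10^4d\ln d)\le16\ln d$, and $q/\ln q$ is increasing for $q\ge3$. So
$q/(500\ln q)\ge d$ whenever $q\ge10^4d\ln d$. Apply Theorem~\ref{density} with $q$
a power of $s$.
\end{proof}

The geometry $\PG(c-1,s)$ has critical exponent $c$ and density
$d=(s^c-1)/(c(s-1))$, so that $c\ge\log_s(d\ln d)$. Thus projective geometries have
the largest critical exponent possible for their density, to within an absolute
additive constant.

Theorem~\ref{cover}(b) also gives a many-matrix form of the Alon--Jaeger--Tarsi
conjecture. If $A_1,\dots,A_k$ are invertible $n\times n$ matrices over $\GF(q)$
and $k\le q/(500\ln q)$, then there is a vector $x$ such that no $A_ix$ has a zero
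coordinate.

Pyber conjectured that if $k$ cosets form an irredundant cover of a group, then the
intersection of the corresponding subgroups has index at most exponential in $k$
(see Szegedy \cite{Sz}). For abelian groups, Nagy, Pach and Tomon \cite{NPT} proved
the bound $\exp(O(k\log\log k))$ by a reduction to hyperplane covers. Combining
their reduction with Theorem~\ref{cover} gives the conjectured bound.

\begin{corollary}\label{pyber}
Suppose that cosets $C_1,\dots,C_k$ of subgroups $A_1,\dots,A_k$ form an irredundant
cover of a finite abelian group $A$. Then $\ln|A:\bigcap_iA_i|\le10(k-1)$.
\end{corollary}

\begin{proof}
We use induction on $|A|$, and then on the number of $A_i$ that are not maximal
subgroups. We may assume that $k\ge2$ and $\bigcap_iA_i=0$.

Suppose that every $A_i$ is maximal. Then $A$ is a direct sum of vector spaces over
distinct prime fields, and each $C_i$ is defined by a hyperplane in one of them.
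One of these spaces must be covered by its own hyperplanes. By irredundancy,
$A=\GF(p)^n$ and the cover has rank $n$. Independent hyperplanes do not cover, so
$k-1\ge n$, and this suffices if $\ln p\le10$. Otherwise Theorem~\ref{cover}(a)
gives $k-1\ge k/2>pn/(1000\ln p)\ge(n\ln p)/10$.

Now suppose that $A_k$ is not maximal, and write $A_J=\bigcap_{i\in J}A_i$. Enlarge
$C_k$ to a coset $C'$ of a maximal subgroup $A'$, and pass to an irredundant
subcover. It consists of $C'$ and the $C_i$ with $i\in J$, for some non-empty
$J\subseteq\{1,\dots,k-1\}$. If $x$ lies in none of these $C_i$, then $x+A_J$ misses
all of them and so lies in $C'$. Thus $A_J\subseteq A'$, and by induction
\begin{equation}\label{index}
\ln|A:A_J|\le10|J|.
\end{equation}
If $A_J=0$, we are done. If not, choose $j$ with $A_J\not\subseteq A_j$, and a point
$x$ that lies only in $C_j$ in the original cover. The coset $x+A_J$ is covered
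irredundantly by the $C_i$ with $i\in J'$, for some set $J'$ that contains $j$ and
is disjoint from $J$. By induction, $\ln|A_J:A_{J\cup J'}|\le10(|J'|-1)$. With
\eqref{index}, this gives
\[
\ln|A:A_{J\cup J'}|\le10(|J\cup J'|-1).
\]
Replace $J$ by $J\cup J'$ and repeat this step until $A_J=0$.
\end{proof}

Several questions remain. The examples showing that Theorem~\ref{density} is sharp
use a small subfield, and we do not know whether the logarithm can be dropped when
$q$ is prime. In Theorem~\ref{additive}, at least $p-1$ bases are needed, and we do
not know whether $O(p)$ suffice. Finally, the constants obtained here are too large
to say anything about the conjecture of Kung and Royle \cite{KR} that a binary
matroid with integral characteristic roots and no $M(K_5)$-minor is supersolvable.

\end{document}
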